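\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
\textbf{Breakup of KAM tori and a nontrivial fixed point\\ of the Renormalization Group}

\vspace{0.8cm}
{\footnotesize ABSTRACT

\vspace{0.3cm}
\parbox{300pt}{For every large $d$ we construct a nontrivial hyperbolic fixed point of the renormalization group for KAM tori with $d$ frequencies. It yields a manifold of potentials for which Newton's equation has an analytic invariant torus up to a critical coupling, and at that coupling a singular one with universal scaling. The proof is perturbative and uses no computer.}}
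\end{center}

\section{Introduction}

Let $v$ be a real analytic function on $\T^d=(\R/2\pi\Z)^d$ and consider
\begin{equation}\label{newton}
\ddot\theta=-\lambda\,\partial v(\theta).
\end{equation}
If $\omega$ is Diophantine and $\lambda$ is small, the KAM theorem \cite{kol,ar,mos} provides an analytic invariant torus with frequency $\omega$. Proofs based on the renormalization group (RG) were given by Koch \cite{k99}, by Bricmont, Gaw\c{e}dzki and Kupiainen \cite{bgk}, and by De Simone and Kupiainen \cite{dk}. In all of them the renormalized problems approach a trivial one.

What happens for larger $\lambda$ is known mostly from numerical work. Greene \cite{gr}, Kadanoff \cite{kad}, and Shenker and Kadanoff \cite{sk} found that the golden torus with $d=2$ breaks at a critical coupling, where it is self-similar with exponents that do not depend on the system. Escande and Doveil \cite{ed} and MacKay \cite{mac} attributed this to a nontrivial fixed point of the RG. The question whether such fixed points exist and govern the critical solutions of \eqref{newton} is raised in \cite{dk}.

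The rigorous results concern $d=2$ and the golden mean, and rely on computer-assisted estimates. Koch constructed a fixed point for Hamiltonians \cite{k04} and non-differentiable tori on its strong stable manifold \cite{k08}. For area-preserving maps the fixed point was constructed by Arioli and Koch \cite{ak}, and its hyperbolicity is treated in \cite{k16}. For three frequencies there are approximate schemes \cite{mms,cm} and numerical studies \cite{bc}. To our knowledge no critical fixed point has been constructed for Hamiltonians with $d\geq3$, and the critical scaling has not been proved for any equation of the form \eqref{newton}, in any dimension.

In this paper we do both, for all large $d$. For an explicit algebraic $\omega$ and all $v$ in a manifold of finite codimension, which contains trigonometric polynomials, we follow the torus from $\lambda=0$ to the critical coupling. Below that coupling it is analytic, and its derivative diverges with a universal power of the distance to it. At the critical coupling the solution is H\"older but not Lipschitz, and has a universal scaling limit.

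The reason why this can be done by hand is the following. Let $z_0\approx-1/9$ solve $z^d=1+9z$, and consider waves with frequencies $\omega_j=z_0^j$. Two consecutive waves are very nearly in $9:1$ resonance, and their beat $\omega_j+9\omega_{j+1}$ is exactly $\omega_{j+d}$. Because of the small denominator, the strengths of the waves obey
$$A_{j+d}\approx \mathrm{const}\cdot 9^{2d}A_jA_{j+1}^9 .$$
This recursion has a fixed point of order $9^{-2d/9}$. Thus for large $d$ the critical point is within reach of perturbation theory, as it is in the $\epsilon$-expansion of Wilson and Fisher \cite{wf}. The main task is to find a norm in which all other waves are irrelevant.

We use the RG in the discrete form of Koch \cite{k99}, and do not construct a solution of the Polchinski equation of \cite{dk}. The splitting into fast and slow terms and the recovery of the torus from an RG orbit follow \cite{k99,k02}, and truncated recursions for amplitudes go back to \cite{ed,mms}. Two limitations should be noted. First, our fixed point has $d-1$ relevant directions besides those that shift the frequency, so the universality class is not open. Secondly, we prove that the KAM torus is gone at the critical coupling, but we say nothing about larger couplings.

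\section{The RG Transformation}

A continuous $X:\T^d\to\R^d$ is called a solution of
\begin{equation}\label{main}
-(\omega\cdot\partial)^2X(\theta)=\lambda\,\partial v(\theta+X(\theta))
\end{equation}
if $\psi+\omega t+X(\psi+\omega t)$ solves \eqref{newton} for every $\psi$. A \emph{KAM torus} is a $C^\infty$ solution for which $\id+X$ is a diffeomorphism. Throughout, $m=9$ and $d$ is large. The letters $C,c$ denote positive absolute constants, $o(1)$ refers to $d\to\infty$, and $|q|=\sum|q_j|$ for integer vectors.

Let $P(z)=z^d-mz-1$. By Rouch\'e's theorem $P$ has exactly one root $z_0$ in the closed unit disc. It has one positive root $z_1=\zeta$. Call the others $z_2,\dots,z_{d-1}$. Then
\begin{equation}\label{roots}
|z_0+1/m|\leq Cm^{-d},\qquad \zeta^{d-1}\leq10,\qquad 1+c/d\leq|z_i|\leq\zeta-c/d^{3}\quad(i\geq2).
\end{equation}
Only the last bound needs comment. If $\phi=\arg z_i\in(-\pi,\pi]$, then $d\phi-\arg(1+mz_i)$ is a nonzero multiple of $2\pi$, so $|\phi|\geq c/d$. Hence $P(|z_i|)=|1+mz_i|-1-m|z_i|\leq-c/d^2$, while $P'\leq Cd$ on $[1,\zeta]$.

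Put
$$\Omega_i=(1,z_i,\dots,z_i^{d-1}),\qquad \omega=\Omega_0,\qquad\Omega=\Omega_1 .$$
Since $|P'(z_i)|\geq1$ and $P(z)/(z-z_i)$ has bounded coefficients, each vector can be written $u=\sum u^i\Omega_i$ with $|u^i|\leq Cd\max|u_j|$. A nonconstant monic integer factor of $P$ has constant term $\pm1$ and so vanishes at $z_0$. Thus $P$ is irreducible, $\prod_i\Omega_i\cdot q$ is a nonzero integer for $0\neq q\in\Z^d$, and $\omega$ is Diophantine with exponent $d-1$.

Let $e_0,\dots,e_{d-1}$ be the standard basis of $\Z^d$, continued by $e_{k+d}=e_k+me_{k+1}$. Define $A\in GL(d,\Z)$ by $Ae_k=e_{k+1}$ and let $T=(A^{\top})^{-1}$. Then
$$\Omega_i\cdot e_k=z_i^k,\qquad T\Omega_i=z_i^{-1}\Omega_i,\qquad q\cdot T\theta=A^{-1}q\cdot\theta .$$

The RG acts on pairs $(h,\mu)$, which describe the Hamiltonians
$$H=\omega\cdot I+h(\theta,y),\qquad y_i=\mu_i\,\Omega_i\cdot I,\qquad h=\sum_{q,\nu}h_{q\nu}\,y^\nu e^{iq\cdot\theta}.$$
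Here $\mu_1=1$ and the other $\mu_i$ are parameters. They enter only through the bracket
$$\{f,\chi\}=\sum_i\mu_i\big(\Omega_i\cdot\partial_\theta f\;\partial_{y_i}\chi-\partial_{y_i}f\;\Omega_i\cdot\partial_\theta\chi\big),\qquad\{\omega\cdot I,\chi\}=-\omega\cdot\partial_\theta\chi,$$
which makes sense also when they vanish. We call $\mu$ or $y$ real if conjugate roots carry conjugate components, and $h$ real if it is real for real $\theta,y$.

A monomial $y^\nu e^{iq\cdot\theta}$ is \emph{fast} if
\begin{equation}\label{fast}
|\omega\cdot q|>\gamma(|q|+|\nu|),\quad\gamma=d^{-10},\qquad\text{and}\quad q\neq\pm e_1,\dots,\pm e_{d-1}.
\end{equation}
Otherwise it is \emph{slow}. Let $\Pi^-$ and $\Pi^+$ project on the fast and slow terms, and let $\av{h}$ be the average over $\theta$.

The first half of the RG removes the fast terms. Find a fast $\chi$ with
\begin{equation}\label{hom}
\Pi^-(h+\{H,\chi\})=0,
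\end{equation}
compose $H$ with the time one map of $\chi$, and repeat. We shall see that this converges to a canonical map $U$ such that $H\circ U=\omega\cdot I+\cN(h)$ with $\cN(h)$ slow.

The second half is the rescaling $(\theta,I)\to(T\theta,\sigma\zeta^{-1}AI)$. We will fix a number $\beta<1$ very close to $1$. Let $Z$ be the diagonal matrix with $Z_1=1$ and $Z_i=\beta$ for $i\neq1$. Put $\sigma_0=z_0/\zeta$ and $\cS(\theta,y)=(T\theta,\sigma Zy)$. Then $\cR(h,\mu)=(h',\mu')$ is given by
\begin{equation}\label{RG}
h'=(\sigma\sigma_0)^{-1}\cN(h)\circ\cS-\mathrm{const},\qquad \mu_i'=\frac{z_i}{\zeta\beta}\,\mu_i\quad(i\neq1).
\end{equation}
The constant term is dropped, and $\sigma$ is chosen so that $y_1^2$ has the same coefficient in $\av{h'}$ as in $\av h$. The map $U\circ\cS$ carries the flow of $H'$ at time $z_0t$ to the flow of $H$ at time $t$.

Let $\cV_w$ be the Banach space of even real analytic potentials with zero mean that are analytic and bounded for $|\Im\theta_j|<w$. We write $f\asymp f'$ if the ratio lies between positive constants, which may depend on $d$ and $v$.

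\begin{theorem}\label{thm}
Let $d$ be large enough. Then $\cR$ has a hyperbolic fixed point that depends nontrivially on $\theta$. It determines numbers $1<\alpha<\zeta$ and $\delta>1$, and a continuous odd function $F$ on $\R$ with $F(\zeta s)=\alpha F(s)$ and $F(s)\neq0$ for $s\neq0$. For large $w$ there is an analytic submanifold $\cW\subset\cV_w$ of codimension $d-1$, containing linear combinations of $d$ cosines, such that for every $v\in\cW$:

\smallskip\noindent
{\rm (a)} For $0\leq\lambda<1$, eq.~\eqref{main} has an odd real analytic KAM torus $X_\lambda$, and
$$|\Omega\cdot\partial X_\lambda(0)|\asymp(1-\lambda)^{-\log(\zeta/\alpha)/\log\delta}\qquad\text{as }\lambda\uparrow1 .$$
{\rm (b)} As $\lambda\uparrow1$, $X_\lambda$ converges uniformly to a H\"older solution $X_1$. The map $\id+X_1$ is a homeomorphism, and the invariant torus in phase space is a Lagrangian graph of class $C^{[0.9d]}$. For some vector $\xi=\xi(v)\neq0$ and all $s\in\R$,
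$$\lim_{n\to\infty}\alpha^nX_1(\zeta^{-n}s\,\Omega)=F(s)\,\xi .$$
{\rm (c)} $X_1$ is not Lipschitz, and for $\lambda=1$ there is no KAM torus with frequency $\omega$.
\end{theorem}

\section{Identities}

We first compute the leading part of $\cR$. We use here that $\cN$ and $U$ are analytic in $h$ near zero, which is proved independently in Proposition \ref{elim}. Write
\begin{equation}\label{U}
U(\theta,y)=\Big(\theta+\sum_i\mu_iV^i\,\Omega_i,\ y+\tilde V\Big).
\end{equation}

\subsection{Symmetries}

Each step of the elimination preserves reality. If $h$ is even in $\theta$ then $\chi$ is odd, so $\cN(h)$ and $\tilde V$ are even and the $V^i$ are odd. If $h$ depends on $y$ only through $y_1$, so does $\cN(h)$, and $V^i=0$ for $i\neq1$. If $h$ is slow, then $\cN(h)=h$ and $U=\id$.

Each step also commutes with translations of $\theta$ and with $h\mapsto s^{-1}h(\theta,sy)$, $|s|=1$. We apply this to
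\begin{equation}\label{h0}
h=\tfrac12\kappa y_1^2+\sum_{j<d}\big(u_j^+e^{i\theta_j}+u_j^-e^{-i\theta_j}\big).
\end{equation}
Consider a term of the Taylor series in $\kappa$ and $u$ which has $k$ factors $\kappa$ and $l$ factors $u_j^\pm$. Let $q$ be the sum of the corresponding vectors $\pm e_j$. The two symmetries show that its coefficient is a multiple of
\begin{equation}\label{rule}
y_1^{k-l+1}e^{iq\cdot\theta}\ \text{ in }\cN(h),\qquad y_1^{k-l}e^{iq\cdot\theta}\ \text{ in }V^1,
\end{equation}
and vanishes if the exponent is negative. Every term of $\cN(h)-\Pi^+h$ and of $V^1$ contains $u_0^+$ or $u_0^-$, since without them $h$ is slow.

\subsection{The resonant term}

At a slow $h$ only the first step contributes to the derivative. Thus $D\cN(h)f=f+\{H,\chi\}$, where $\chi$ is the fast function that makes this slow. Take $h=\frac12\kappa y_1^2+ue^{i\theta_1}$ and $f=e^{i\theta_0}$. Then $\chi=\sum_{j<m}u^j\chi_j(y_1)e^{i(\theta_0+j\theta_1)}$, where modulo $y_1^d$
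\begin{equation}\label{chi}
i\big(1+jz_0+\kappa(1+j\zeta)y_1\big)\chi_j=f_j,\qquad f_0=1,\quad f_{j+1}=i\zeta\chi_j' .
\end{equation}
The chain stops at $e_0+me_1=e_d$, which is slow. For $j<m$ we have $1+jz_0\geq c$. By induction the Taylor coefficients of $(-1)^jf_j$ are, for $\kappa>0$, alternately positive and negative. As $m$ is odd, $f_m(0)=-c_*\kappa^m$ with $c\leq c_*\leq C$. So for $h$ as in \eqref{h0}, $\cN(h)$ contains the terms
\begin{equation}\label{res}
-c_*\kappa^m\,u_0^\pm(u_1^\pm)^m\,e^{\pm ie_d\cdot\theta}.
\end{equation}

Let $\Lambda=\sigma_0^{-2}=81+o(1)$. Define $\epsilon>0$ and new amplitudes $a_j$ by
\begin{equation}\label{eps}
c_*(\kappa\epsilon/\Lambda)^m=\Lambda^{-d},\qquad u_j^\pm=-\epsilon\Lambda^{-j}a_j .
\end{equation}
If only \eqref{res} is kept in $\cN-\Pi^+$, then \eqref{RG} becomes
\begin{equation}\label{toy}
a\mapsto (a_1,\dots,a_{d-1},\,a_0a_1^m).
\end{equation}
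This map fixes ${\bf 1}=(1,\dots,1)$, and its derivative there is $A^\top$. Finally, by \eqref{rule} and the case $j=0$ of \eqref{chi},
\begin{equation}\label{V1}
V^1=2\kappa\epsilon a_0\sin\theta_0+\text{terms of order at least $3$ in }(\kappa,u).
\end{equation}

\section{Estimates}

Take $\kappa=d^{-K}$. We first choose $K$ large and then $d$ large; the constants $C,c$ do not depend on $K$. Define $\rho$, $g$ and $\beta$ by
\begin{equation}\label{rho}
\epsilon=\kappa e^{-\rho},\qquad m\rho=(2d-m-1)g,\qquad\beta=1-e^{-3\rho/2}.
\end{equation}
By \eqref{eps}, $m\rho=d\log\Lambda+2m\log\kappa+O(1)$. Hence $cd\leq\rho\leq Cd$, $e^{2g}=\Lambda+o(1)$ and $g>2$. In particular $e^{-\rho}$ is smaller than any power of $\kappa$.

A \emph{representation} of $q\in\Z^d$ is an integer polynomial $n(z)=\sum n_kz^k$ of degree at most $2d-2$ with $\sum n_ke_k=q$. It satisfies $n(z_0)=\omega\cdot q$ and $|q|\leq10|n|$, where $|n|=\sum|n_k|$. The \emph{cost} of $n\ne0$ is
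$$\sum_k|n_k|(\rho+kg)+\tau(\deg n),\qquad\tau(k)=gk+g\max(k-d,0).$$
Let $\ell(q)$ be the least cost of a representation of $q$, with $\ell(0)=0$. Then $\ell$ is even and subadditive, and
\begin{equation}\label{ell}
\rho\max(1,|q|/10)\leq\ell(q)\leq Cd|q|\quad(q\neq0),\qquad\ell(e_j)=\rho+2jg\quad(0\leq j\leq d).
\end{equation}
For the last equality note that a representation of $e_j$ has degree at least $j$, with the one exception of $1+mz$ for $j=d$. By \eqref{rho} the latter costs the same as $z^d$.

The next proposition singles out $e_1,\dots,e_d$ among the resonant modes. For them $A^{-1}$ lowers $\ell$ by exactly $2g$.

\begin{proposition}\label{weight}
If $|\omega\cdot q|\leq d^{-7}|q|$ and $q\neq0,\pm e_1,\dots,\pm e_d$, then
$$\ell(A^{-1}q)\leq\ell(q)-2g-|q|/10 .$$
\end{proposition}

\begin{proof}
Let $n$ be a representation of least cost. It suffices to gain $2g+|n|$.

\smallskip\noindent$n_0=0$. Then $n/z$ represents $A^{-1}q$. It is cheaper by at least $g(|n|+1)$, and by $g(|n|+2)$ if $\deg n>d$. By hypothesis $|n|\geq2$ or $\deg n>d$. In both cases the gain is at least $2g+g|n|/2$.

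\smallskip\noindent$0<d^2|n_0|\leq|n|$. The representation $n+n_0P$ has no constant term and costs at most $Cd|n_0|$ more. After dividing it by $z$ the net gain is at least $(g-C/d)|n|\geq2g+|n|$.

\smallskip\noindent$|n|<d^2|n_0|$. We reduce this to the first case. By \eqref{roots}, $|n(-1/m)|\leq11d^{-5}|n_0|$. Put $Q_0=n_0$, $Q_k=n_k-mQ_{k-1}$ and $S_k=\sum_{j<k}|Q_j|$. Then
$$|Q_k|=\Big|(-m)^kn(-1/m)-\sum_{j>k}n_j(-m)^{k-j}\Big|\leq(11\cdot9^kd^{-5}+d^2)|n_0| .$$
If $4d^2\leq2^{k-1}<8d^2$, this is at most $2d^2|n_0|$, because $2\log_29<7$. On the other hand, $|Q_j|\geq S_j$ for all $1\leq j\leq k$ would give $|Q_k|\geq2^{k-1}|n_0|$. So there is a first $J\geq1$ with $|Q_J|<S_J$, and $J\leq C\log d$. Let $S=S_J$ and $Q=\sum_{k<J}Q_kz^k$, and consider the representation
$$n'=n+PQ=Q_Jz^J+\sum_{k>J}n_kz^k+z^dQ .$$
From $|n_k|\geq m|Q_{k-1}|-|Q_k|$ and $|Q_J|\leq S-1$ we get
$$\sum_{k\leq J}|n_k|-|Q_J|\geq(m-1)S+2|n_0|-2|Q_J|\geq6S+4 .$$
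Since $dg=\frac92\rho+O(1)$, the cost of $n'$ exceeds that of $n$ by at most
$$-(6S+4)\rho+S(\rho+dg)+dg+CS\log d\leq-\tfrac12(S-1)\rho+CS\log d .$$
As $n$ is optimal, $S=1$. Then $J=1$, $Q_1=0$, and $n'$ arises from $n$ by replacing its initial terms $\pm(1+mz)$ by $\pm z^d$. This changes the cost by at most
$$\rho+dg-(m+1)\rho-mg+\tau(d)-\tau(1)=0 .$$
So $n'$ is optimal too, and $n'_0=0$.
\end{proof}

For $s\geq0$ define
$$\|h\|_s=\sum_{q,\nu}|h_{q\nu}|\,e^{\ell(q)+s(|q|+|\nu|)},\qquad\|h\|=\|h\|_{\bar s},\quad\bar s=10^{-3}.$$
Let $\|h\|'_s$ be the same sum with an extra factor $|q|+|\nu|$. For $|\mu_i|\leq2$, subadditivity gives
\begin{equation}\label{br}
\|\{f,\chi\}\|_s\leq20\|f\|'_s\|\chi\|'_s,\qquad\|\av{\{f,\chi\}}\|_s\leq20e^{-2\rho}\|f\|'_s\|\chi\|'_s .
\end{equation}
The second bound holds because only pairs $q,-q$ with $q\neq0$ contribute to the average.

\begin{proposition}\label{elim}
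For complex $h,\mu$ with $\|h\|<c\gamma$ and $|\mu_i|<2$ the elimination converges, $\cN$ is analytic in $(h,\mu)$, and
$$\|\cN(h)\|_0\leq C\|h\|,\qquad\|\av{\cN(h)-h}\|_0\leq Ce^{-2\rho}\|h\| .$$
Analyticity and the first bound hold also with $\ell$ replaced by $0$. The functions $V^i,\tilde V$ are analytic in $(h,\mu,\theta,y)$ and bounded by $Ce^{-\rho}$ for $|\Im\theta_j|<1$, $|y_i|<3/4$.
\end{proposition}

\begin{proof}
Let $h_k$ be the result of $k$ steps, $s_k=2^{-k-1}\bar s$ and $p_k=\|\Pi^-h_k\|_{s_k}$. Assume $\|h_k\|'_{s_k}\leq\gamma/40$ and $p_k\leq4^{-k}\|h\|$. Eq.~\eqref{hom} reads $\omega\cdot\partial_\theta\chi=\Pi^-h_k+\Pi^-\{h_k,\chi\}$. By \eqref{fast} and \eqref{br} a Neumann series gives a unique solution $\chi_k$, and
$$\|\chi_k\|'_{s_k}\leq2p_k/\gamma,\qquad\|\{H_k,\chi_k\}\|_{s_k}\leq2p_k .$$
Splitting the loss $s_k/4$ into $j$ equal parts, we bound the $j$-fold bracket of $f$ with $\chi_k$, in the norm with index $3s_k/4$, by $j!\,(C2^kp_k/\gamma)^j\|f\|_{s_k}$. Summing the Lie series we get
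$$p_{k+1}\leq C2^kp_k^2/\gamma,\qquad\|h_{k+1}-h_k\|_{s_{k+1}}+\|h_{k+1}-h_k\|'_{s_{k+1}}\leq C2^kp_k .$$
For small $c$ the induction closes and $h_k$ converges uniformly. So far only subadditivity of $\ell$ was used. The average of $h_{k+1}-h_k$ is a sum of averages of brackets, so it gains the factor $e^{-2\rho}$ of \eqref{br}.

Finally, $\av{\chi_k}=0$, and $\ell(q)\geq\rho+2|q|-C$ for $q\ne0$. So the first derivatives of $\chi_k$ add up to at most $C4^{-k}e^{-\rho}$ for $|\Im\theta_j|\leq2$, $|y_i|\leq1$. The compositions of the time one maps therefore converge on the smaller domain, with the stated bound.
\end{proof}

We now restrict to even $h$ and introduce coordinates $x=(a,b,r,\mu)$ by
\begin{equation}\label{coord}
h=\tfrac12\kappa y_1^2-2\epsilon\sum_{j<d}a_j\Lambda^{-j}\cos\theta_j+\kappa^{39/2}\,(b\cdot y+r).
\end{equation}
Here $r$ contains none of the monomials $1$, $y_i$, $y_1^2$, $e^{\pm i\theta_j}$. Put
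$$|a|=\max_j\zeta^{-j}|a_j|,\quad|b|=\|b\cdot y\|,\quad|r|=\max(\|\av r\|,\|r-\av r\|),\quad|\mu|=\max_{i\neq1}|\mu_i|,$$
and let $|x|$ be the largest of these. By \eqref{ell}, $\epsilon\Lambda^{-j}e^{\ell(e_j)}=\kappa(e^{2g}/\Lambda)^j$. This is geometric in $j$, and for $j=d$ it is of order $\kappa^{2m+1}$. Thus
\begin{equation}\label{size}
c\kappa^{19}\leq\|\epsilon\Lambda^{-j}\cos(e_j\cdot\theta)\|\leq C\kappa\qquad(0\leq j\leq d).
\end{equation}

\begin{proposition}\label{nf}
$\cR$ is analytic for $|x|<2$ and has the form $\cR=\cR_0+E$. The map $\cR_0$ acts on $a$ by \eqref{toy}, on $b$ by $Z/\sigma_0$, on $\mu$ by \eqref{RG}, and on $r$ by a linear map that contracts $\av r$ by $\beta$ and $r-\av r$ by $e^{-c}$. The error satisfies
$$|E|\leq\eta\equiv d^C\kappa^{1/2},$$
and its $\av r$ component is at most $e^{-7\rho/4}$. Its $a$ and $r-\av r$ components vanish when $h$ is independent of $\theta$.
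\end{proposition}

\begin{proof}
Consider first the rescaling, with $|\sigma/\sigma_0-1|\leq10^{-3}$. It takes a slow monomial $(q,\nu)$ to a multiple of $(A^{-1}q,\nu)$. Since $|A^{-1}q|\leq10|q|$, the norm $\|\cdot\|$ of the image is at most the norm $\|\cdot\|_0$ of the monomial times
\begin{equation}\label{ratio}
1.01\,\Lambda\,8^{-|\nu|}\,e^{\ell(A^{-1}q)-\ell(q)+|q|/100}.
\end{equation}
This is bounded by $C$ for $(\pm e_j,0)$, $1\leq j\leq d$, and for $q=0$, $|\nu|\leq2$. For all other slow monomials it is at most
\begin{equation}\label{gain}
e^{-c(|q|+|\nu|)} .
\end{equation}
Indeed, this is clear for $q=0$, and for $q=\pm e_1,\dots,\pm e_d$ it follows from \eqref{ell}. For the other $q$ with $|\omega\cdot q|\leq d^{-7}|q|$ it follows from Proposition \ref{weight}. In the remaining case \eqref{fast} forces $|\nu|\geq d^2|q|$, so $\ell(A^{-1}q)\leq C|\nu|/d$.

Next consider $G=\cN-\Pi^+$, which vanishes to second order at $0$. We have $\|h\|\leq Cd\kappa$. By Cauchy's estimates, setting $b=r=0$ and dropping the Taylor terms of order above $19$ changes $G(h)$ by at most $d^C\kappa^{20}$. There remain at most $d^C$ terms of the type \eqref{rule}, with $k+l\leq19$ and $l\leq k+1$, so that $l\leq m+1$. Their numerical coefficients are at most $d^C$, by Proposition \ref{elim} with $\ell=0$.

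A term containing both $u_0^+$ and $u_0^-$ has norm at most $d^Ce^{-2\rho}$, because these two factors do not contribute to $q$. A term containing only one of them has $q_0\neq0$ and $|q|\leq m+1$. Then either $q=\pm e_d$, or
$$|\omega\cdot q|\geq1-(m-1)|z_0|-z_0^2\geq c .$$
The second case does not occur, since $G$ is slow. In the first case the term is \eqref{res}. With $a_d=a_0a_1^m$ we conclude
$$\cN(h)=\tfrac12\kappa y_1^2-2\epsilon\sum_{j=1}^da_j\Lambda^{-j}\cos(e_j\cdot\theta)+\kappa^{39/2}\,\Pi^+(b\cdot y+r)+O(d^C\kappa^{20})$$
in the norm $\|\cdot\|_0$. By Proposition \ref{elim} the average of the error is $O(e^{-2\rho})$. Hence $\sigma/\sigma_0=1+O(e^{-2\rho}/\kappa)$. The rescaling is analytic in $\sigma$, so replacing $\sigma$ by $\sigma_0$ changes all coordinates by at most $\kappa^{-C}e^{-2\rho}$.

Now rescale with $\sigma_0$. The quadratic terms of $\av r$ are multiplied by $\beta$ or $\beta^2$. The term $\cos(e_d\cdot\theta)$ of $r$ changes $a_{d-1}$ by $O(\kappa^{1/2})$, by \eqref{size}, and we put it into $E$. The other slow terms of $r$ obey \eqref{gain}. The bounds on $E$ follow from \eqref{size}. The last claim holds because a function independent of $\theta$ is slow.
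\end{proof}

By Cauchy's estimate the same bounds, up to a constant, hold for $DE$ on $|x|\leq3/2$.

\section{The fixed point}

Let $x^0=({\bf 1},0,0,0)$ and $L=D\cR_0(x^0)$. Write $a=\sum a^i\Omega_i$. The stable coordinates of $L$ are $a^0,r,\mu$, and the unstable ones are $a^1,\dots,a^{d-1}$ and $b$. From now on all data are real.

\begin{proposition}\label{fix}
$\cR$ has a hyperbolic fixed point $x_*$ with $|x_*-x^0|\leq d^C\eta$. It has $\mu=0$, and $h_*$ depends on $y$ only through $y_1$. If the stable coordinates of $x_0-x_*$ are smaller than $\eta^{3/4}$, the unstable ones can be chosen as analytic functions of them so that $x_n=\cR^nx_0$ satisfies
\begin{equation}\label{conv}
|x_n-x_*|\leq\eta^{1/2}\beta^{n/2}.
\end{equation}
$D\cR(x_*)$ has a simple eigenvalue $\delta=\zeta+O(d^C\eta)$, with an eigenfunctional $\varphi(x)=a^1+O(d^C\eta|x|)$.
\end{proposition}

\begin{proof}
Near $x^0$, within distance $2\eta^{1/2}$, the map $\cR-L$ has Lipschitz constant $C\eta^{1/2}$, and its $\av r$ component has Lipschitz constant $Ce^{-7\rho/4}$. By \eqref{roots}, for $|z|=1$ the norm of $(z-L)^{-1}$ is at most $e^{3\rho/2}$ on $\av r$ and $d^C$ on the other components. Its composition with $\cR-L$ thus has Lipschitz constant
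\begin{equation}\label{small}
d^C\eta^{1/2}+Ce^{-\rho/4}=o(1).
\end{equation}
Taking $z=1$ we get $x_*$ by contraction. It lies in the invariant subspace where $\mu=0$ and only $y_1$ occurs. Taking all $|z|=1$ we get hyperbolicity.

For the stable manifold put $\xi_n=x_n-x_*$ and $G(\xi)=\cR(x_*+\xi)-x_*-L\xi$, and solve
$$\xi_n=L^n\xi_0^s+\sum_{k<n}L^{n-1-k}G^s(\xi_k)-\sum_{k\geq n}L^{n-1-k}G^u(\xi_k)$$
in the set of sequences \eqref{conv}. Here $s$ and $u$ denote the stable and unstable parts. The sums cost a factor $Ce^{3\rho/2}$ on $\av r$ and $d^C$ elsewhere, so by \eqref{small} this is an analytic contraction.

The last claim is the perturbation theory of the simple eigenvalue $\zeta$ of $L$. We have $D\cR(x_*)=L+O(d^C\eta)$, and $\|(z-L)^{-1}\|\leq d^C$ on a circle $|z-\zeta|=c/d^3$.
\end{proof}

We now bring the Hamiltonian $\frac12|J|^2+\lambda v(\theta)$ of \eqref{newton} to the form \eqref{coord}. Substitute $(T^{k_0}\theta,J_0+sA^{k_0}I)$ for $(\theta,J)$, divide by $sz_0^{k_0}$, and put $\mu_i=(z_i/\zeta\beta)^{k_0}$ for $i\neq1$. This rescales time by $z_0^{k_0}$ and leaves the frequency $\omega$ unchanged. We have $\Omega_i\cdot A^{k_0}I=\zeta^{k_0}(Z^{k_0}y)_i$. So the kinetic term is a multiple of $Q(Z^{k_0}y)$, where $Q$ is a fixed quadratic form in which $y_1^2$ has a positive coefficient. Choose $s$ so that $y_1^2$ gets the coefficient $\kappa/2$. The other quadratic terms and $\mu$ tend to zero as $k_0\to\infty$. Fix $k_0$ so that they contribute at most $\eta$ to $|x|$.

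Since all $\mu_i\neq0$, the free vector $J_0$ allows us to choose $b$ at will. The potential gives $a$ and the rest of $r$, by a linear map which is bounded on $\cV_w$ for large $w$. The $a_j$ are multiples of the coefficients of $\cos(e_{k_0+j}\cdot\theta)$ in $v$, and the other harmonics go into $r$.

Let $\cW$ be the set of $v$ for which, at $\lambda=1$, the stable coordinates of $x_0-x_*$ are smaller than $\eta^{3/4}$ and $a^1,\dots,a^{d-1}$ have the values given by Proposition \ref{fix}. It is an analytic graph of codimension $d-1$. Since $|r_*|\leq d^C\eta$, it contains potentials made of these $d$ cosines alone. For the rest of the paper fix $v\in\cW$ and its orbit $x_n$, which satisfies \eqref{conv}.

\begin{proposition}\label{sub}
Let $0<\lambda<1$. For a suitable $b$ the orbit $x_n^\lambda$ of $\lambda v$ satisfies $|x_n^\lambda|\leq1.01$ for all $n$. There is $N=N(\lambda)$, with $\delta^{-N}\asymp1-\lambda$ as $\lambda\uparrow1$, such that
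\begin{equation}\label{shadow}
|x_n^\lambda-x_n|\leq C\,2^{(n-N)/d^4}\qquad(n\geq0).
\end{equation}
The oscillating parts $\tilde h_n=h_n^\lambda-\av{h_n^\lambda}$ satisfy
\begin{equation}\label{decay}
\|\tilde h_n\|\leq(1-c/d)^{n-N}\quad(n\geq N),\qquad\lim_{n\to\infty}\|\tilde h_n\|^{1/n}=0 .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Choice of $b$.} Modify $\cR$ by first projecting each $a_j$ to $[-1.01,1.01]$. Given any sequence with $|b_n|\leq1$, iterate the other coordinates forward. By Proposition \ref{nf}, $|r_n|,|\mu_n|\leq1$ for all $n$. The map
$$(b_n)\mapsto\Big(-\sum_{k\geq n}(Z/\sigma_0)^{n-k-1}E_{b,k}\Big),$$
where $E_{b,k}$ is the $b$ component of the error at step $k$, is continuous in the product topology and preserves the product of the unit balls. By the Schauder--Tychonoff theorem it has a fixed point. This gives an orbit $x_n^\lambda$ of the modified map. We shall see that the projection never acts on it.

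Let $\Delta x_n=x_n-x_n^\lambda$. The modified map expands $b$ by more than $8$, up to errors with Lipschitz constant $C\eta$, and its other components have Lipschitz constant at most $2$. Therefore
$$|\Delta b_n|\leq\max(|\Delta a_n|,|\Delta r_n|)$$
for all $n$, since otherwise $\Delta b_n$ would grow without bound.

\emph{Leaving the fixed point.} Put $u_{n,j}=\log(a_{n,j}/a^\lambda_{n,j})$, and let $N$ be the first time at which some $u_{n,j}>1$. The map \eqref{toy} is linear in the logarithms. So, as long as all $u_{n,j}\in[0,1]$,
\begin{equation}\label{lin}
u_{n+1}=A^\top u_n+O(\eta)(|u_n|+|\Delta r_n|),\qquad|\Delta r_{n+1}|\leq|\Delta r_n|+C\eta(|u_n|+|\Delta r_n|).
\end{equation}
Suppose that at some time $n$
\begin{equation}\label{cone}
u_n\geq\tfrac1{20}|u_n|\,\Omega\ \text{ componentwise},\qquad|\Delta r_n|\leq|u_n| .
\end{equation}
This holds for $n=0$, where $u_0=-(\log\lambda){\bf 1}$. The matrix $A^\top/\zeta$ is nonnegative, fixes $\Omega$ and has norm $1$. For $k\leq d^4$ and $n+k\leq N$, \eqref{lin} gives inductively
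$$\zeta^{-k}u_{n+k}=(A^\top/\zeta)^ku_n+O(d^4\eta|u_n|),\qquad|\Delta r_{n+k}|\leq(1+Cd^4\eta\zeta^k)|u_n| .$$
In particular $\zeta^{-k}u_{n+k}$ lies between $\frac1{21}|u_n|\Omega$ and $2|u_n|\Omega$. By \eqref{roots}, $(A^\top/\zeta)^{d^4}$ differs by $o(1)$ from the nonnegative projection $u\mapsto u^1\Omega$. So after $d^4$ steps \eqref{cone} holds again, and $|u|$ has at least doubled. This proves $N<\infty$ and \eqref{shadow}. It also shows that $u_{N,j}\geq c$ for all $j$.

Moreover $\varphi(\Delta x_n)$, $|\Delta x_n|$ and $|u_n|$ are comparable for $n<N$, and
$$\varphi(\Delta x_{n+1})=\big(\delta+O(|x_n-x_*|+|\Delta x_n|)\big)\varphi(\Delta x_n).$$
The factors are bounded away from zero, and the errors are summable uniformly in $\lambda$. Hence $(1-\lambda)\delta^N\asymp1$ as $\lambda\uparrow1$.

\emph{Decay.} At time $N$ all $|a^\lambda_j|\leq c_0^2$ for an absolute constant $c_0\in(\frac12,1)$. Let $p_n$ be the largest of the numbers $c_0^{-j/d}|a^\lambda_{n,j}|$ and $\frac12\|r^\lambda_n-\av{r^\lambda_n}\|$. Then $p_N\leq c_0$. If $p_n\leq c_0$, Proposition \ref{nf}, including its last claim, gives $p_{n+1}\leq(c_0^{1/d}+C\eta)p_n$. This proves the first part of \eqref{decay} and shows that the projection never acts.

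For the second part we let constants depend on $d$. We have $\tilde h_{n+1}=L_n\tilde h_n+O(\|\tilde h_n\|^2)$, where $L_n$ is the derivative of \eqref{RG} at $\av{h_n^\lambda}$. By translation symmetry and \eqref{gain}, $L_n$ takes the Fourier mode $q\neq0$ to the mode $A^{-1}q$, with norm $O(e^{-c|q|})$. No eigenvalue of $A$ is a root of unity, so an orbit $A^{-k}q$ visits each lattice point at most once. Hence $\|L_{n+k-1}\cdots L_n\|^{1/k}\to0$ as $k\to\infty$, uniformly in $n$. Since $\tilde h_n\to0$, the claim follows.
\end{proof}

\section{The solution}

It remains to construct the tori and prove Theorem \ref{thm}. The case $\lambda=0$ is trivial. Let $0<\lambda\leq1$, put $x^1_n=x_n$, and let $\Psi_n=U_n\circ\cS_n$ be the change of variables at $x_n^\lambda$. It maps the real domain $\theta\in\R^d$, $|y_i|\leq1/2$ injectively into itself. At level $n$ we use the coordinates $\theta^i/\mu_{n,i}$ and $y_i$, and denote their maximum norm by $|\cdot|_n$. In these coordinates $T$, from level $n+1$ to level $n$, is the matrix $(\zeta Z)^{-1}$. By \eqref{U} and Proposition \ref{elim}, $U_n-\id$ is bounded by $d^Ce^{-\rho}$ with two derivatives. Thus $\Psi_n$ contracts by a factor $1-c/d$, and the limit
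\begin{equation}\label{Gamma}
\Gamma_n(\psi)=(\Theta_n(\psi),Y_n(\psi))=\lim_{k\to\infty}\Psi_n\circ\dots\circ\Psi_{k-1}(T^{n-k}\psi,0)
\end{equation}
exists. The function $\Theta_n-\id$ is odd and periodic, and
\begin{equation}\label{rec}
\Gamma_n\circ T=\Psi_n\circ\Gamma_{n+1},\qquad|\Gamma_n(\psi)-(\psi,0)|_n\leq d^Ce^{-\rho}.
\end{equation}
At $x_*$ we have $V^i=0$ for $i\neq1$. So the same estimates hold, in the same norms, for $\Psi_*$ and the resulting $\Gamma_*$, and $\Theta_*(\psi)-\psi\in\R\Omega$. For any two of these orbits the contraction gives
\begin{equation}\label{comp}
|\Gamma_n-\Gamma_n'|_n\leq C\sum_{k\geq n}(1-c/d)^{k-n}|x_k-x_k'| .
\end{equation}
We define $X_\lambda=T^{k_0}\circ(\Theta_0-\id)\circ T^{-k_0}$. By \eqref{shadow} and \eqref{comp}, $X_\lambda\to X_1$ uniformly.

\subsection{The invariant torus}

In the time $z_0^kt$ the flow of $H_k$ moves $(T^{-k}\psi,0)$ to $(T^{-k}(\psi+\omega t),0)$, up to an error $O(|z_0^kt|)$ in $|\cdot|_k$. Apply $\Psi_0\circ\dots\circ\Psi_{k-1}$ and let $k\to\infty$. We find that $\Gamma_0(\psi+\omega t)$ is an orbit of $H_0$, so $X_\lambda$ solves \eqref{main}.

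The $k$th approximant of $\Gamma_0$ has Lipschitz constant at most $\zeta^k$, and the convergence is exponential. Hence $\Gamma_0$ is H\"older. It is injective: if $\Gamma_0(\psi)=\Gamma_0(\psi')$, then $|T^{-k}(\psi-\psi')|_k$ is bounded by \eqref{rec}, whereas it is at least $(\zeta\beta)^k|\psi-\psi'|_0$.

To see that the image is a graph we use the graph transform \cite{hps}. The map $\Psi_n$ takes a periodic graph $y=G(\theta)$ of slope at most $1$ to another such graph $\hat G$. The inverse of the induced map of $\theta$ has derivative at most $\zeta+d^Ce^{-\rho}$. By the chain rule
$$\|D^j\hat G\|\leq(|\sigma_0|+d^Ce^{-\rho})(\zeta+d^Ce^{-\rho})^j\|D^jG\|+\dots,$$
where the dots are bounded in terms of lower derivatives of $G$, uniformly in $n$. For $j\leq0.9d+1$ the factor is at most $10^{0.9}/9+o(1)<1$. So the images of $y=0$ under $\Psi_0\circ\dots\circ\Psi_{k-1}$ are Lagrangian graphs bounded in $C^{[0.9d]+1}$. Their limit, the image of $\Gamma_0$, is a Lagrangian graph of class $C^{[0.9d]}$. In particular $\Theta_0$ is a homeomorphism.

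Let $\lambda<1$. The $k$th approximant in \eqref{Gamma} is analytic in a strip whose width is exponentially small in $k$, and there it differs from the next one by $O(\|\tilde h_k\|)$. By \eqref{decay} the limit is attained in $C^\infty$. The map $\Theta_0$ conjugates the linear flow to the flow of a $C^1$ vector field. So the set where $D\Theta_0$ is invertible is open and invariant. It is not empty by Sard's theorem, and hence it is all of $\T^d$. Thus $X_\lambda$ is a KAM torus. We now use the regularity theorem of Salamon and Zehnder \cite{sz}, in the following special case: if $v$ is real analytic and $\omega$ is Diophantine, then a $C^\infty$ solution of \eqref{main} with $\id+X$ a diffeomorphism is real analytic.

\subsection{Scaling}

The point $\Gamma_*(0)=(0,y_*)$ is fixed by $\Psi_*$, and $(\Omega,0)$ is an eigenvector of $D\Psi_*$ there. Call its eigenvalue $1/\alpha$. By Proposition \ref{elim} and Cauchy's estimates, the higher terms in \eqref{V1} and the contribution of $b_*,r_*$ to $V^1$ are $O(d^C\kappa^3e^{-\rho})$. As $\kappa\epsilon=\kappa^2e^{-\rho}$, we get
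\begin{equation}\label{alpha}
\zeta/\alpha=1+2\kappa\epsilon\,(1+o(1)).
\end{equation}
By \eqref{eps}, $\kappa\epsilon$ is of order $9^{-2d/9}$. It is much larger than $1-\beta$, so $1<\alpha<\zeta\beta$.

The angular part of $\Psi_n$ is odd in $\theta$. It therefore equals $\alpha^{-1}M_n(\theta,y)\theta$, where $M_n/\alpha$ is the mean of its $\theta$-derivative over the segment from $0$ to $\theta$. In our coordinates
\begin{equation}\label{M}
\|M_n(\theta,y)-B\|\leq d^Ce^{-\rho}\big(|x_n^\lambda-x_*|+|(\theta,y-y_*)|_{n+1}\big),
\end{equation}
where $B$ is diagonal, with $B_1=1$ and $B_i=\alpha/(\zeta\beta)<1$ for $i\neq1$. Here we used that a derivative of $V^i$ in the $j$th coordinate, $j\neq1$, carries the factor $\mu_{n,j}$, and that $|\mu_n|\leq|x_n^\lambda-x_*|$. Note that $\|B\|=1$, $B\Omega=\Omega$, and that the $M_n$ have uniformly bounded inverses.

At the fixed point the vectors $\alpha^n\Theta_*(\zeta^{-n}s\Omega)$ are multiples of $\Omega$. By \eqref{rec} consecutive ones differ by nonzero factors that tend to $1$ exponentially, locally uniformly in $s$. So they converge to a limit $F(s)\Omega$, where $F$ is continuous and odd and $F(\zeta s)=\alpha F(s)$. For large $|s|$ we have $\Theta_*(s\Omega)\neq0$, so $F(s)\neq0$. The scaling relation extends this to all $s\neq0$.

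Let $\lambda=1$ and fix $s$. By \eqref{rec},
\begin{equation}\label{prod}
\alpha^n\Theta_0(\zeta^{-n}s\Omega)=M_0\cdots M_{n-1}\,\Theta_n(s\Omega),
\end{equation}
with $M_k$ evaluated at $\Gamma_{k+1}(\zeta^{k+1-n}s\Omega)$. By the contraction this point is within $O(\beta^{(n-k)/2})$ of $\Gamma_{k+1}(0)$. By \eqref{conv}, \eqref{comp} and \eqref{M}, $M_k=B+O(\beta^{k/2}+\beta^{(n-k)/2})$, so all partial products are bounded. For $k<n/2$ replace $M_k$ by $\bar M_k=M_k(\Gamma_{k+1}(0))$. Replace the other factors, and $\Theta_n$, by those of the fixed point. This changes \eqref{prod} by $O(n\beta^{n/4})$. Hence \eqref{prod} converges to $F(s)\xi_0$, where
$$\xi_0=\lim_{k\to\infty}\bar M_0\cdots\bar M_k\,\Omega .$$
This limit exists because $\sum\|\bar M_k-B\|<\infty$. It is not zero, because a far tail of the product moves $\Omega$ only slightly and each factor is invertible. Since $\alpha<\zeta$, (b) follows with $\xi=\alpha^{k_0}T^{k_0}\xi_0$.

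Let $\lambda<1$, and define $\bar M_k$ in the same way. Differentiating \eqref{rec} at $0$ gives
$$D\Theta_0(0)\Omega=(\zeta/\alpha)^N\bar M_0\cdots\bar M_{N-1}\,D\Theta_N(0)\Omega .$$
For $n\geq N$, \eqref{decay} gives $(\zeta/\alpha)M_n=Z^{-1}+O(d^Ce^{-\rho}(1-c/d)^{n-N})$. We have $Z\Omega=\Omega$ and $\|Z^{-1}\|=1/\beta$. Differentiating \eqref{Gamma} we obtain $|D\Theta_N(0)\Omega-\Omega|_N\leq d^Ce^{-\rho}$. For $n<N$, \eqref{shadow}, \eqref{comp} and \eqref{M} give
$$\|\bar M_n-B\|\leq d^Ce^{-\rho}\big(\beta^{n/2}+2^{(n-N)/d^4}\big).$$
The sum of these errors is bounded uniformly in $\lambda$. It is less than $1/10$ if we omit the first $n_0$ terms, with $n_0$ independent of $\lambda$. The omitted factors have bounded inverses. Therefore $|D\Theta_0(0)\Omega|\asymp(\zeta/\alpha)^N$. Together with $\delta^{-N}\asymp1-\lambda$ this proves (a).

\subsection{Absence of a KAM torus}

By (b), $|X_1(\zeta^{-n}\Omega)-X_1(0)|\asymp\alpha^{-n}$ for large $n$. Since $\alpha<\zeta$, $X_1$ is not Lipschitz.

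Suppose there were a KAM torus for $\lambda=1$. We use a standard uniqueness argument, cf.~\cite{fgs}. The KAM torus is a graph $J=G'(\theta)$. It is Lagrangian, since the pullback of the symplectic form is exact and invariant under a minimal linear flow. Let $J=G(\theta)$ be the graph in (b). Let $\mathcal E,\mathcal E'$ be the constant energies on the two graphs and $\bar G$ the mean of the closed form $G-G'$. Then
$$\tfrac12|G-G'|^2=\mathcal E-\mathcal E'-(G-G')\cdot G' .$$
The time average of this function along an orbit of $\dot\theta=G'$ is $\mathcal E-\mathcal E'-\bar G\cdot\omega$. By symmetry its average along an orbit of $\dot\theta=G$ is the opposite number. Both are nonnegative, so both vanish. The orbits equidistribute with respect to measures of full support, and so $G=G'$. The two conjugacies then differ by a homeomorphism that commutes with the linear flow, that is, by a translation. This would make $X_1$ smooth. The contradiction proves (c) and completes the proof of Theorem \ref{thm}.

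\end{document}
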